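# Private Circuits with Linear Overhead

Claude

*Autonomous unpublished manuscript*

## Abstract

The multiplication gadget of Ishai, Sahai and Wagner resists $t$ probes using $\Theta(t^2)$ gates. We construct a gadget with $O(t)$ gates, which is optimal. It uses $t+1$ additive shares and is perfectly $t$-strongly non-interfering. It is constructible in deterministic polynomial time, and the same circuit works over every finite ring, including $\mathbb F_2$. We also give a linear-size refresh gadget with the same properties.

Consequently, every circuit of size $s$ has a masked version of size $O(ts)$ that remains perfectly secure when $t$ wires are probed in every gadget. This is a constant fraction of the wires. The construction alternates expander-based distance amplification with Dinur's gap amplification. Its constants are very large.

## 1. Introduction

Masking represents a secret $a$ by $n$ random shares with sum $a$. A *gadget* computes on shares in such a way that a few intermediate values reveal nothing. The standard composable requirement is $t$-strong non-interference ($t$-SNI) with $n=t+1$ shares [3].

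Kura and Takashima [1] characterize non-interference as conditional independence. They use this to verify the standard multiplication and refresh gadgets at every order $t$. Both gadgets have $\Theta(t^2)$ gates. We determine the least possible size of gadgets meeting these specifications: it is $\Theta(t)$.

### Previous results

**Multiplication.** To our knowledge, the best size bound with $t+1$ additive shares over $\mathbb F_2$ is still the $O(t^2)$ of Ishai, Sahai and Wagner [2], whose gadget was proved $t$-SNI in [3]. Improvements were known for other cost measures or in other settings.

- Belaïd et al. reduce the randomness to $O(t\log t)$ [4]. Over large fields they reduce either the randomness or the number of bilinear products to $O(t)$ [5]. The total size remains at least quadratic. Goyal, Ishai and Song reduce the randomness of a whole circuit to $O(t\log ts)$ [6].
- FFT-based masking has size $O(t\log t)$ and uses a different encoding [7, 8]; see also [9]. The proofs in [7, 8] need a large field or a probing-security hypothesis on the FFT.
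- Wire shuffling achieves running-time overhead linear in $t$, with statistical rather than perfect security [2, 10].
- Packed secret sharing lowers the overhead by amortizing over many gates [11].

**Refreshing.** The best bound we know for a $t$-SNI refresh with $t+1$ shares is $O(t\log t)$ [12]. The linear-size expander refresh of [13] tolerates a number of probes that is a constant fraction of the number of shares.

**Leakage rate.** The compiler of [13] tolerates worst-case probes at rate $\Omega(1/\log t)$ for general circuits, and at a constant rate for affine circuits. Constant-rate *random* probing is achievable with overhead polynomial in the security parameter [13, 14, 15]. Over sufficiently large fields the exponent can approach 1 [16].

### New results

We prove a conditional-independence property that we call *separation* (Definition 3). It implies SNI.

**Theorem 1.** There are an absolute constant $c$ and a deterministic algorithm that, given $n$, constructs in time $\mathrm{poly}(n)$ gadgets on $n$ shares for multiplication, addition, subtraction, refreshing and copying. Each has at most $cn$ gates and is separating over every finite ring. In particular, for every $t$ there are $t$-SNI multiplication and refresh gadgets with $t+1$ shares and $O(t)$ gates.

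All gates are counted, including random gates. The bound is optimal up to the constant, since a gadget must read its input shares.

**Theorem 2.** Let $C$ be a deterministic circuit over a finite ring, with $s$ gates, inputs and outputs in total. Let $t\ge1$. One can construct in polynomial time a circuit made of $O(s)$ gadgets of size $O(t)$ that maps independent uniform $(2t+1)$-sharings of the inputs of $C$ to sharings of its outputs. It has the following properties.

1. The view of an adversary who adaptively probes up to $t$ wires in **every** gadget is independent of the inputs of $C$.
2. For an absolute constant $p>0$, if every wire leaks independently with probability $p$, the leakage is within statistical distance $O(s2^{-t})$ of a distribution independent of the inputs.

Thus Boolean circuits can be protected against constant-rate random probing, with error $\varepsilon$, at overhead $O(\log(s/\varepsilon))$.

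These results are asymptotic. The multiplication gadget is not competitive at practical orders. Our optimality claim concerns gadgets, and not compilers that amortize over many gates.

### Method and credits

By Beaver's reduction [17], it suffices to generate hidden random values $a',b'$ and their product, each as a sum of $O(n)$ terms. We take $a',b'$ to be linear functions of two random vectors, and we treat certain sparse linear checks of those vectors as public. Modulo the checks, $a'b'$ must be a sparse inner product. At the same time, $a'$ and $b'$ must stay hidden given the checks and any $D$ coordinates.

We alternate two transformations and track the ratio $\rho$ of size to $D$.

- *Spreading* lengthens the inner product by a constant factor and adds a constant to $\rho$.
- *Amplification* multiplies $D$ by a constant and halves $\rho$.

A round therefore acts as $\rho\mapsto\rho/2+O(1)$, and the size stays linear.

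Spreading combines multiplication from dual codes [18] with Alon–Edmonds–Luby amplification [19], as in its quantum version [20]. Amplification adapts Dinur's proof [21], with expander replacement [22], walks of random length [23] and linearity testing [24]. Meir [25] earlier applied gap amplification to linear codes. We need integer versions that preserve a bilinear identity, so we prove them in full. Our linear gadgets build on the graph arguments of [13, 26].

## 2. Definitions

Let $R$ be a finite ring with identity, not necessarily commutative. Circuits have binary gates $+,-,\times$, constant gates, and random gates that output independent uniform elements of $R$. The gadgets of Theorem 1 use only integer constants.

A *wire* is an input or the output of a gate. Fan-out is free. Making it explicit changes sizes by a constant factor and creates no new values. An *execution* is an assignment to the inputs and random gates. The *boundary shares* of a gadget are its input and output shares.

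**Definition 3.** A gadget on $n$ shares is *separating* if the following hold.

- **(U)** For all fixed input shares, the output sharings are independent uniform sharings of the correct values.
- **(S)** For every set $P$ of fewer than $n$ wires, there is a set $B$ of at most $|P|$ boundary shares such that the conditional distribution of the values on $P$, given all boundary shares, depends only on those in $B$.

Condition (S) says $P\perp\text{boundary}\mid B$. It is the formulation of [1] with the outputs included, and is a form of the input-output separation of [8].

A gadget with $t+1$ shares and one output sharing is *$t$-SNI* if the following holds. For every set $P$ of wires and set $O$ of output shares with $|P|+|O|\le t$, their joint distribution depends on at most $|P|$ shares of each input.

Separation implies SNI. To sample $(P,O)$, first sample the output shares in $B\cup O$. There are fewer than $n$ of them, so by (U) they are uniform whatever the inputs. Then sample $P$ using (S). Only the input shares in $B$ are needed.

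We use one standard result on expanders [21, §2; 27].

**Expander fact.** For every $\omega>0$ there is a $d$ such that, for every $N\ge1$, one can construct in time $\mathrm{poly}(N)$ a $d$-regular multigraph on $N$ vertices whose normalized adjacency matrix has norm at most $\omega$ on vectors of sum zero.

Repeating edges replaces $d$ by any multiple. Fix such a family with $\omega=1/2$ and degree $d_1\ge8$, and call its members *standard expanders*. In a standard expander, every set $U$ of at most half the vertices has at least $2|U|$ outgoing edges.

## 3. Linear gadgets

Call the inputs and outputs of a circuit its *terminals*. An assignment to the terminals is *balanced* if the inputs and the outputs have the same sum.

**Lemma 4.** For all $k,l\ge1$ one can construct a circuit $\mathsf{Sum}_{k,l}$ with $k$ inputs, $l$ outputs and $O(k+l)$ gates, whose wires are integer linear functions of the execution, such that:

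1. The terminals of every execution are balanced.
2. For every set $P$ of wires there is a set $B$ of at most $|P|$ terminals such that every balanced assignment vanishing on $B$ is realized by an execution vanishing on $P$.

*Proof.* Let $m=k+l$. Take a standard expander on $N=4d_1m$ vertices, called the core, and discard its loops. Add one vertex for each terminal and join it to its own group of $4d_1$ core vertices, with the groups disjoint. Orient all edges.

A *flow* assigns elements of $R$ to the edges and terminals so that inflow equals outflow at each vertex. An input enters at its terminal vertex, and an output leaves at its terminal vertex. Every flow is balanced.

Fix a spanning tree rooted at the vertex of the last output. The circuit draws all non-tree edges and all other outputs at random. Working from the leaves to the root, it uses conservation to compute each parent edge and finally the last output. This takes $O(m)$ gates, and executions correspond bijectively to flows. Every wire is a signed sum of values incident to a single vertex. Charge it to that vertex.

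If $|P|\ge m$, let $B$ contain all terminals. Otherwise, delete the $p\le|P|$ core vertices to which wires of $P$ are charged.

Any union of remaining core components that has at most $N/2$ vertices has at most $d_1p$ outgoing core edges, and hence at most $d_1p$ vertices. Some component $\Omega$ must have more than $N/2$ vertices. This is clear for $p=0$. For $p>0$, if there were no such component, adding components one at a time would give a union of size in $(d_1p,2d_1p]$. That is impossible because $2d_1p\le N/2$. Thus $\Omega$ misses at most $(d_1+1)p$ core vertices.

Let $B$ consist of the terminals whose vertex is charged by $P$ or has no neighbor in $\Omega$. Then
$$|B|\le |P|-p+\frac{(d_1+1)p}{4d_1}\le|P|.$$
The other terminal vertices, together with $\Omega$, form a connected graph with no vertex charged by $P$. Route the given balanced assignment along a spanning tree of that graph, and put zero on all other edges. ∎

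Taking $P=\emptyset$ shows that every balanced assignment is realized. By linearity, the outputs for fixed inputs are therefore uniform subject to their sum.

Suppose two balanced assignments agree on $B$. Their difference is realized by an execution vanishing on $P$. Adding that execution is a bijection between the executions realizing the two assignments, and it preserves the values on $P$. This proves (S).

Hence $\mathsf{Sum}_{n,n}$ is a separating refresh and $\mathsf{Sum}_{2n,n}$ is a separating addition. For subtraction, first negate the second input sharewise. For copying, apply two independent refreshes to the same input and take the union of their sets $B$. It remains to construct multiplication.

## 4. Multiplication from product pairs

The *weight* of an integer vector or matrix is the sum of the absolute values of its entries. A matrix of weight $w$, or its transpose, can be applied with at most $w$ additions and subtractions.

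A *system* $(H,E,\lambda)$ consists of two integer matrices and an integer row vector, all with the same column set $V$. Its *size* is $|V|$. The rows of $H$ are *checks*. The rows of $E$ are *ports*, indexed by a set $X$. The *width* of the system is the largest column weight of the matrix obtained by stacking $H$ and $E$. Its *row weights* are those of the same matrix.

The system is *$(D,\alpha)$-hiding* if, for all $P\subseteq V$ and $Y\subseteq X$ with $|P|\le D$ and $|Y|\le\alpha|X|$, there is $z\in\mathbb Z^V$ with
$$Hz=0,\qquad z|_P=0,\qquad (Ez)|_Y=0,\qquad \lambda z=1.$$

A *product pair* consists of two systems with the same port set, together with integer matrices $A_1,A_2$, such that for all $r,s$,
$$(\lambda_1r)(\lambda_2s)=\langle E_1r,E_2s\rangle+\langle A_1H_1r,s\rangle+\langle r,A_2H_2s\rangle. \tag{1}$$
This is an identity of integer bilinear forms. It therefore holds over every ring, with the factors involving $r$ on the left.

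The matrices $A_1,A_2$ are given by circuits of additions and subtractions, which may use the constant 0. The total size of these circuits is the *cost* of the pair. Size, width, row weights and hiding of a pair refer to both of its systems.

**Proposition 5.** There are absolute constants $K_*\ge2$ and $\Delta\ge1$ such that, for every power $D$ of $K_*$, one can construct in time $\mathrm{poly}(D)$ a $(D,0)$-hiding product pair with $D$ ports, size $O(D)$, cost $O(D)$, bounded width, and row weights at most $\Delta$.

We prove this in Sections 5–7.

### Proof of Theorem 1

Take the pair of Proposition 5 for the least admissible $D\ge\Delta n$. On sharings $(a_i)$ of $a$ and $(b_i)$ of $b$, the gadget proceeds as follows.

1. Draw uniform $r\in R^{V_1}$ and $s\in R^{V_2}$.
2. Compute $h_1=H_1r$, $h_2=H_2s$, $E_1r$ and $E_2s$ row by row. Compute $A_1h_1$ and $A_2h_2$ from $h_1,h_2$.
3. Feed the shares $a_i$ and the terms $-\lambda_{1,v}r_v$ into a one-output $\mathsf{Sum}$ circuit, obtaining $e=a-\lambda_1r$. Use a second such circuit to obtain $f=b-\lambda_2s$.
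4. Feed the following terms, for all $v$ and $x$, into a third $\mathsf{Sum}$ circuit with $n$ outputs:
$$ef,\quad e(\lambda_{2,v}s_v),\quad(\lambda_{1,v}r_v)f,\quad(E_1r)_x(E_2s)_x,\quad(A_1h_1)_vs_v,\quad r_v(A_2h_2)_v.$$

The size is $O(n)$. By (1), the terms in step 4 sum to $(e+\lambda_1r)(f+\lambda_2s)=ab$. Lemma 4 now gives (U).

For (S), call a wire *local* if it is a function of $(h_1,h_2,e,f)$, at most $\Delta$ coordinates of $r$, and at most $\Delta$ coordinates of $s$. All wires outside the three $\mathsf{Sum}$ circuits are local. So are all terminals of those circuits other than the boundary shares.

Let $|P|<n$. Partition $P$ into sets $P_1,P_2,P_3$ of wires of the three $\mathsf{Sum}$ circuits and a remainder $P_0$. Lemma 4 gives terminal sets $B_1,B_2,B_3$. Let $B$ be the set of boundary shares among them, so $|B|\le|P|$. Let $P^*$ consist of $P_0$ and the other members of $B_1\cup B_2\cup B_3$.

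The set $P^*$ has fewer than $n$ wires, all local. They involve at most $D$ coordinates of each of $r$ and $s$. By hiding, there are integer vectors $z_1,z_2$ that vanish on those coordinates and satisfy $H_iz_i=0$ and $\lambda_iz_i=1$.

Take two possible assignments to the boundary shares that agree on $B$. Write their input secrets as $(a,b)$ and $(\tilde a,\tilde b)$. We transform an execution with the first boundary into one with the second.

- Replace $r$ by $r+z_1(\tilde a-a)$ and $s$ by $s+z_2(\tilde b-b)$. With the new input shares, the values $h_1,h_2,e,f$ are unchanged. So are all wires in $P^*$.
- In the $i$-th $\mathsf{Sum}$ circuit, the required change of terminal values is balanced and vanishes on $B_i$. Add an execution that realizes this change and vanishes on $P_i$, using one fixed choice for each possible change.

This map preserves every value on $P$. It is injective: the image determines the original $r,s$, hence the three terminal changes, and hence the original execution. By symmetry the two sets of executions have the same size, so the map is a bijection.

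Conditioned on its boundary, an execution is uniform among those with that boundary. The two conditional distributions on $P$ therefore agree, which proves (S). ∎

## 5. Spreading

Fix $\kappa=1/200$ and $\alpha=\kappa^2/2$ for the rest of the paper.

A *$(k,m)$-code* is a pair of integer linear maps $U_1,U_2:\mathbb Z^k\times\mathbb Z^h\to\mathbb Z^m$ with two properties:

- $\langle U_1(a,u),U_2(b,u')\rangle=\langle a,b\rangle$ for all $a,b,u,u'$.
- For each $i$, each $a$, and each set $Y$ of at most $\kappa m$ positions, some $u$ makes $U_i(a,u)$ vanish on $Y$.

We call $u$ the *mask*.

**Lemma 6.** For every $k$, a $(k,m)$-code exists for all sufficiently large even $m$.

*Proof.* We first show that a uniformly random $0/1$ matrix with $v$ rows and $w$ columns maps $\mathbb Z^w$ onto $\mathbb Z^v$, except with probability at most
$$(1+v^2)\,2^{v-\lfloor w/2\rfloor}. \tag{2}$$
Over any field, an $i$-dimensional subspace contains at most $2^i$ vectors with entries in $\{0,1\}$, because it projects injectively onto some $i$ coordinates (Odlyzko's observation). Exposing the rows in turn shows that the left or right half of the matrix has rank below $v$ over a given field with probability at most $2^{v-\lfloor w/2\rfloor}$.

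If the left half has rank $v$ over $\mathbb Q$, fix a nonzero $v\times v$ minor of it. Its absolute value is at most $v!$, so it has at most $v^2$ prime divisors. Apply the rank bound to the independent right half modulo each of these primes. Outside an event of probability (2), the whole matrix has rank $v$ modulo every prime, so it is onto.

Now put $m=2h$. Choose random $0/1$ matrices $\Lambda$ of shape $k\times h$ and $M$ of shape $h\times h$. For all $Y_1,Y_2\subseteq[h]$ with $|Y_1|+|Y_2|\le h/100$, we require two matrices to be onto:

- $\Lambda$ stacked on the rows $Y_2$ of $M$, with the columns $Y_1$ deleted;
- the rows $Y_1$ of $M^{\mathsf T}$, with the columns $Y_2$ deleted.

For $h\ge100k$, each has at most $h/50$ rows and at least $0.99h$ columns. By the entropy bound there are at most $2^{0.1h}$ pairs $(Y_1,Y_2)$. By (2) and a union bound, suitable $\Lambda,M$ exist for all large $h$.

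Let $\Lambda^+$ be an integer right inverse of $\Lambda$. Define
$$U_1(a,u)=(x,-Mx),\quad\text{where }x=\Lambda^+a+(I-\Lambda^+\Lambda)u,$$
$$U_2(b,u')=(\Lambda^{\mathsf T}b+M^{\mathsf T}u',\;u').$$
Their inner product is $\langle\Lambda x,b\rangle=\langle a,b\rangle$. As $u$ varies, $x$ ranges over all integer solutions of $\Lambda x=a$. The two surjectivity conditions thus give the vanishing property for $U_1$ and $U_2$, respectively. ∎

We use only two codes, both of constant size, so they can be built into the algorithm.

**Lemma 7 (Spreading).** There are absolute integer constants $q\ge5$, $c_0$, and an even $K\ge2$ with the following property. Suppose a product pair has port set $X$ with $1\le|X|\le D$, has size at most $W$ and width at most $q$, and is $(D,\alpha/2)$-hiding. Then one can construct a $(D,\alpha)$-hiding product pair with $K|X|$ ports, size at most $W+c_0D$, and width at most $q$. The cost increases by $O(W+D)$, and the largest row weight increases by $O(D/|X|)$.

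*Proof.* Choose an expander family with $\omega^2\le\kappa\alpha/8$, of a degree $d_0$ for which a $(1,d_0)$-code exists. Choose an even $K$ for which a $(d_0,K)$-code exists. Use the adjacency matrix of the expander on $X$ to define a bipartite multigraph between two copies of $X$.

**The encoder.** Encode $a\in\mathbb Z^X$ in two stages. At each left vertex $x$, encode $a_x$ with the $(1,d_0)$-code and put one symbol on each incident edge. At each right vertex, encode the $d_0$ incoming symbols with the $(d_0,K)$-code.

Using the $i$-th map of each code throughout gives maps
$$U_i:\mathbb Z^X\times\mathbb Z^J\to\mathbb Z^{X'},\qquad X'=X\times[K],$$
where $J$ indexes all mask coordinates. We have $|J|=O(|X|)$, and the row and column weights of $U_i$ are bounded by an absolute constant. Choose $q\ge5$ larger than this constant. Applying the code identity twice gives $\langle U_1(a,u),U_2(b,u')\rangle=\langle a,b\rangle$.

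**Claim.** Let $Y'\subseteq X'$ with $|Y'|\le\alpha|X'|$, and let $F\subseteq X\sqcup J$. There is $Y\subseteq X$ with $|Y|\le\alpha|X|/4+d_0|F|$ such that, for each $i$ and each $a$ vanishing on $Y$, some $u$ makes $(a,u)$ vanish on $F$ and $U_i(a,u)$ vanish on $Y'$.

Call a right vertex *heavy* if more than $\kappa K$ of its positions lie in $Y'$. The heavy vertices have density $\mu\le\alpha/\kappa=\kappa/2$. Call a left vertex *lost* if more than $\kappa d_0$ of its edges lead to heavy vertices.

Over a uniform left vertex, the fraction of such edges has mean $\mu$ and variance at most $\omega^2\mu$. By Chebyshev's inequality, the lost vertices have density at most $4\omega^2\mu/\kappa^2\le\alpha/4$.

Let $Y$ contain the lost vertices, the left vertices with an input or mask coordinate in $F$, and all neighbors of right vertices with a mask coordinate in $F$. This set has the stated size. Choose masks as follows.

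- At left vertices in $Y$, use the zero mask. All their symbols are then zero.
- At other left vertices, make the symbols sent to heavy vertices zero.
- A right vertex that is heavy or has a mask coordinate in $F$ now receives only zeros. Use the zero mask there.
- At other right vertices, make the positions in $Y'$ zero.

This proves the claim.

**The new systems.** Put $m=\lceil4d_0D/(\alpha|X|)\rceil$. For each coordinate in $X\sqcup J$, add $m$ columns to the first system. Let $(a,u)$ denote the vector of sums of these groups of $m$ new variables. The new checks are $H_1r$ and $E_1r-a$. The new ports are $U_1(a,u)$. Extend $\lambda_1$ by zero. Treat the second system in the same way, writing $(b,u')$ for its sums.

This adds at most $c_0D$ columns for an absolute constant $c_0$. Old columns keep their weights, and new columns have weight at most $q$. The largest row weight increases by $O(m)$.

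To verify hiding, fix at most $D$ columns and a set $Y'$ of at most $\alpha|X'|$ ports. Let $F$ be the set of coordinates all of whose $m$ columns were chosen. Then $|F|\le D/m$, so the claim gives a set $Y$ with $|Y|\le\alpha|X|/2$.

Apply the old hiding property to $Y$ and the chosen old columns, obtaining $z$. Put $a=E_iz$ and take $u$ from the claim. Place each nonzero coordinate of $(a,u)$ on one of its unchosen columns, and set the other new variables to zero. This is the required vector.

Finally,
$$\langle E_1r,E_2s\rangle=\langle U_1(a,u),U_2(b,u')\rangle+\langle E_2^{\mathsf T}(E_1r-a),s\rangle+\langle a,E_2s-b\rangle.$$
The vectors $E_1r-a$ and $E_2s-b$ are new checks. Substituting into (1) therefore gives an identity of the same form. The extra work is to apply $E_2^{\mathsf T}$, add the result, and copy each $(E_2s-b)_x$ to the $m$ columns of $a_x$. This costs $O(W+D)$. ∎

## 6. Amplification

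**Lemma 8 (Amplification).** There are absolute constants $L_0,\rho_0$ such that the following holds for all integers $L\ge L_0$ and $\rho\ge\rho_0$. Suppose a product pair has $D$ ports, size at most $\rho D$ and width at most $q$, and is $(D,\alpha)$-hiding. Then one can construct a $(2LD,\alpha/2)$-hiding product pair with the same port set, size $L\rho D$, and width at most $5$. Its row weights are $O_{L,\rho}(1)$, and the cost increases by $O_{L,\rho}(D)$.

It is essential that $L_0$ does not depend on $\rho$. We transform each system separately and restore (1) at the end. Put $W=\rho D$.

### 6.1 Hiding as unsatisfiability

Let $G=\mathbb Q/\mathbb Z$. Given a system, introduce a $G$-valued unknown $\pi_c$ for each check, an unknown $\xi_x$ for each port, and one further unknown $g$. Each column $v$ gives an equation
$$(H^{\mathsf T}\pi+E^{\mathsf T}\xi)_v+\lambda_vg=0. \tag{3}$$
Conversely, every list of integer equations of this form defines a system.

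**Duality.** For any $D'$ and $\alpha'$, a system is $(D',\alpha')$-hiding if and only if every assignment with $g\ne0$ and $|\operatorname{supp}\xi|\le\alpha'|X|$ violates more than $D'$ equations.

To see this, fix $P$ and $Y$. Form a matrix by stacking $H$, the rows $Y$ of $E$, the rows $P$ of the identity, and $\lambda$. Hiding asks that $(0,\dots,0,1)$ lie in its integer column span. Every nonzero element of a finitely generated abelian group is detected by a homomorphism to $G$. Applying this to the cokernel, hiding fails for $P,Y$ exactly when some $G$-valued row vector $(\pi,\xi_Y,y_P,g)$ with $g\neq0$ annihilates the matrix. Since $y_P$ is unrestricted, this says that (3) holds outside $P$.

### 6.2 Bounding occurrences

Apart from its $g$-term, each equation is a signed sum of at most $q$ occurrences of unknowns. Write an empty sum as $y-y$, for an arbitrary unknown $y\ne g$.

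Replace each occurrence by a new *copy* of its unknown. For each port $x$, add $\rho$ further copies of $\xi_x$, called *marked* copies. Add dummy copies, belonging to no unknown, until there are exactly $N=(q+1)W$ copies.

Put a standard expander on the copies of each unknown, and impose equality along its non-loop edges. Call these equalities and the rewritten equations the *reduced equations*. Each contains between 1 and $q$ copies, and each copy occurs in at most $d_1+1$ of them.

Given an assignment $\sigma$ to the copies, let $\bar\sigma$ give each old unknown a most frequent value among its copies, or zero if it has none. A copy is *deviant* if it disagrees with that value. Every class of equal deviant values contains at most half the copies of its unknown. By edge expansion, the number of deviant copies is at most the number of violated equalities. Each copy lies in at most one rewritten equation. Hence:

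**(R)** If $\sigma$ violates at most $D$ reduced equations, then at most $D$ copies are deviant, and $\bar\sigma$ violates at most $D$ old equations.

### 6.3 Powering

Start with a standard expander on all $N$ copies. Add an edge between any two distinct copies that share a reduced equation. Add loops to make the graph regular of degree $d=2d_1+q+1$. Every vertex receives a loop. The walk matrix $M$ of this graph has norm at most $\omega=1-d_1/(2d)$ on vectors of sum zero.

Let $T$ be a positive integer, to be fixed shortly. Let $\mathcal B(a)$ be the ball of radius $T$ around a vertex $a$. An *opinion* at $a$ is a function $F_a:\mathcal B(a)\to G$. Given opinions, $\xi$ and $g$, an ordered pair $(a,b)$ has the following linear *conditions*:

- $F_a(u)=F_b(u)$ for each $u\in\mathcal B(a)\cap\mathcal B(b)$.
- $F_a$ and $g$ satisfy each reduced equation whose copies all lie in $\mathcal B(a)$.
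- If $a$ is a marked copy of $\xi_x$, then $F_a(a)=\xi_x$.

The pair *fails* if any condition is violated. A *random pair* consists of the endpoints of a random walk whose start is uniform and whose length is uniform in $\{0,\dots,2T-1\}$. Put $\theta=1/(2q)$.

**Claim A.** There is a constant $c_1$, depending only on $q$ and $d_1$, with the following property. If a random pair fails with probability $\varepsilon\le\theta^2/32$, then some assignment $\sigma$, with the same $g$, violates at most $c_1\varepsilon N/T$ reduced equations and disagrees with $\xi$ on at most $c_1\varepsilon N$ marked copies.

*Proof.* Let $\nu_u$ be the endpoint distribution of a walk from $u$ whose length is uniform in $\{0,\dots,T-1\}$. Call a step $(u,v)$ *bad* if independent $a\sim\nu_u$ and $b\sim\nu_v$ form a failing pair with probability at least $\theta$. Let $\beta$ be the probability that one step of the stationary walk is bad.

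Let $Z$ count the bad steps in the walk defining a random pair. Condition on the length being $i+1+j$ and on step $i+1$ being $(u,v)$. By reversibility, the endpoints are then those of independent walks of lengths $i$ and $j$ from $u$ and $v$. Summing over $0\le i,j<T$ gives
$$\mathbb E[Z\,\mathbf 1_{\rm fail}]\ge\frac{T^2}{2T}\,\beta\theta=\frac{T\beta\theta}{2}.$$

Consider the probability that the step entering a given vertex is bad, and the probability that the step leaving it is bad. Both are $[0,1]$-valued functions of the vertex with mean $\beta$. The spectral bound thus shows that steps $i<j$ of a stationary walk are both bad with probability at most $\beta^2+\omega^{j-i-1}\beta$. Therefore
$$\mathbb E[Z^2]\le\frac{6T\beta}{1-\omega}+4T^2\beta^2.$$
Cauchy–Schwarz gives $(T\beta\theta/2)^2\le\varepsilon\,\mathbb E[Z^2]$. Since $4\varepsilon\le\theta^2/8$, it follows that
$$\beta\le\frac{48\,\varepsilon}{\theta^2(1-\omega)T}. \tag{4}$$

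Call a vertex *good* if no step leaving it is bad. At most $d\beta N$ vertices are not good. For good $u$, the loop at $u$ shows that two independent samples of $F_a(u)$, with $a\sim\nu_u$, agree with probability greater than $1-\theta$. Some value therefore has probability greater than $1-\theta$. Call it $\sigma(u)$. Define $\sigma$ arbitrarily at the other vertices.

Consider a reduced equation whose copies $u_1,\dots,u_k$ are all good. Draw $a\sim\nu_{u_1}$ and $b_i\sim\nu_{u_i}$ independently. With probability greater than $1-2k\theta\ge0$, all pairs $(a,b_i)$ pass and $F_{b_i}(u_i)=\sigma(u_i)$ for all $i$. In that event, $F_a$ satisfies the equation and agrees with $\sigma$ on its copies. So $\sigma$ satisfies the equation. Thus $\sigma$ violates at most $(d_1+1)d\beta N$ reduced equations.

By Markov's inequality, at most $4\varepsilon N$ starting vertices have conditional failure probability at least $1/4$. Let $u$ be a good marked copy of $\xi_x$ outside this set. The walk from $u$ has length below $T$ with probability $1/2$. So, with probability greater than $(1-\theta)/2\ge1/4$, its endpoint $b$ has $u\in\mathcal B(b)$ and $F_b(u)=\sigma(u)$. Some such pair $(u,b)$ passes, giving
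$$\sigma(u)=F_b(u)=F_u(u)=\xi_x.$$
Hence at most $(d\beta+4\varepsilon)N$ marked copies disagree with $\xi$. Both bounds now follow from (4). ∎

Fix $T=\lceil1600\,c_1(q+1)\rceil$. This is an absolute constant. The sizes of the balls and the number of conditions per pair are now bounded by absolute constants.

### 6.4 Returning to short equations

Move all terms of each condition to the left side. The sum of any subset of the conditions of $(a,b)$ has the form
$$w\cdot F_a+w'\cdot F_b-\delta\xi_x+\gamma g=0. \tag{5}$$
Here $\gamma\in\mathbb Z$ and $\delta\in\{0,1\}$, with $\delta=0$ unless $a$ is a marked copy of $\xi_x$. The entries of the integer vectors $w,w'$ are bounded in absolute value by an absolute integer constant $w_0\ge1$. Call integer vectors with this bound *small*.

Let $I_a=\{1,\dots,Q\}^{\mathcal B(a)}$. Choose the constant $Q$ so that translation by any small vector changes the uniform distribution on $I_a$ by at most $1/100$ in total variation.

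The new unknowns are $\xi$, $g$, and the entries of a table
$$f_a:\{-w_0,\dots,2Q+w_0\}^{\mathcal B(a)}\to G$$
for each vertex $a$. The table entries play the role of $\pi$. Write $\partial_wf(y)=f(y+w)-f(y)$. We use two distributions on equations.

**Test 1.** Choose $a$ uniformly and $y,y'\in I_a$ independently and uniformly. Require
$$f_a(y)+f_a(y')-f_a(y+y')=0.$$

**Test 2.** Choose a random pair $(a,b)$ and a uniform subset of its conditions, with sum (5). Choose $y\in I_a$ and $y'\in I_b$ independently and uniformly. Require
$$\partial_wf_a(y)+\partial_{w'}f_b(y')-\delta\xi_x+\gamma g=0.$$

Each equation has at most five occurrences of unknowns other than $g$.

**Claim B.** If an assignment violates the two tests with probabilities $\eta_1,\eta_2$, then there are opinions for which, with the same $\xi$ and $g$, a random pair fails with probability at most $200\eta_1+3\eta_2$.

*Proof.* Call $a$ *linear* if Test 1, conditioned on $a$, is violated with probability at most $1/100$. At most a $100\eta_1$ fraction of the vertices are not linear.

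Let $a$ be linear and $w$ small. Each of the equalities
$$f_a(y+w)+f_a(y')=f_a(y+y'+w),\qquad f_a(y)+f_a(y'+w)=f_a(y+y'+w)$$
fails with probability at most $0.02$. Thus $\partial_wf_a(y)=\partial_wf_a(y')$ with probability at least $0.96$. It follows that $\partial_wf_a(y)$ takes one value $\ell_a(w)$ with probability at least $0.96$.

Suppose $w$, $w'$ and $w+w'$ are small. In the identity
$$\partial_{w+w'}f_a(y)=\partial_wf_a(y)+\partial_{w'}f_a(y+w),$$
all three terms take their majority values with probability at least $1-0.04-0.04-0.05>0$. So $\ell_a(w+w')=\ell_a(w)+\ell_a(w')$. Every small vector can be reached from zero by unit steps through small vectors. Hence $\ell_a(w)=w\cdot F_a$, where $F_a$ lists the values of $\ell_a$ on the standard basis vectors. Choose arbitrary opinions at the other vertices.

Suppose $a,b$ are linear and $(a,b)$ fails. Toggling one violated condition shows that (5) is violated for at least half of the subsets. For each subset, both differences in Test 2 take their majority values with probability at least $0.92$. Test 2 is therefore violated with conditional probability at least $0.46>1/3$. Both endpoints of a random pair are uniform, and the claim follows. ∎

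### 6.5 The new system is hiding

Given the starting vertex, each test makes boundedly many uniform choices from sets of bounded size. All its conditional probabilities are therefore multiples of $1/L_1$ for an absolute integer constant $L_1$. So each test is the uniform distribution on a list of $NL_1$ equations.

Put $L_0=2(q+1)L_1$. The two lists together have $L_0W$ equations. For $L\ge L_0$, repeat them $\lfloor L/L_0\rfloor$ times, and pad with equations $0=0$ to length $LW$. Each test occupies at least a quarter of the result. Let $(H',E',\lambda')$ be the corresponding system.

Its size is $L\rho D$ and its width is at most 5. An entry of $f_a$ occurs only in equations whose starting vertex is within distance $2T$ of $a$. The unknown $\xi_x$ occurs only in equations starting at its $\rho$ marked copies. The row weights are thus $O_{L,\rho}(1)$.

Take an assignment with $|\operatorname{supp}\xi|\le\alpha D/2$ that violates at most $2LD$ new equations. By duality, it suffices to prove $g=0$.

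We have $\eta_1+\eta_2\le8/\rho$. Claim B gives opinions with failure probability $\varepsilon\le1600/\rho$. Set
$$\rho_0=\max\{51200/\theta^2,\;2(T+1)/\alpha\}.$$
Then $\varepsilon\le\theta^2/32$ and $c_1\varepsilon N\le1600\,c_1(q+1)D\le TD$. By Claim A, some $\sigma$ violates at most $D$ reduced equations and disagrees with $\xi$ on at most $TD$ marked copies.

By (R), $\bar\sigma$ violates at most $D$ old equations. If its value at a port $x$ differs from $\xi_x$, then each of the $\rho$ marked copies of that port is deviant or disagrees with $\xi_x$. The number of such ports is at most
$$(D+TD)/\rho\le\alpha D/2.$$
So $\bar\sigma$ is nonzero on at most $\alpha D$ ports. The old system is $(D,\alpha)$-hiding, so duality forces $g=0$, as required.

### 6.6 The product identity survives

Treat the old unknowns $(\pi,\xi,g)$ as formal variables. Give each copy the value of its unknown, and give dummy copies the value zero. Let $F_a$ be the restriction of this assignment to $\mathcal B(a)$, and put $f_a(y)=y\cdot F_a$. This expresses the vector of table entries as
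$$\pi'=\Psi^{\mathsf T}\pi+\Theta^{\mathsf T}\xi,$$
where the integer matrices $\Psi,\Theta$ have weight $O(W)$.

Under this substitution, the left side of each Test 1 equation vanishes. The left side of each Test 2 equation becomes that of (5). All agreement and equality conditions vanish, leaving a sum of boundedly many left sides of old equations. Hence there is an integer matrix $\Phi$ of weight $O(LW)$ such that
$$H'^{\mathsf T}\pi'+E'^{\mathsf T}\xi+\lambda'^{\mathsf T}g=\Phi^{\mathsf T}\bigl(H^{\mathsf T}\pi+E^{\mathsf T}\xi+\lambda^{\mathsf T}g\bigr).$$
Comparing coefficients gives
$$H\Phi=\Psi H',\qquad E\Phi=E'+\Theta H',\qquad\lambda\Phi=\lambda'. \tag{6}$$

Do this for both systems, and substitute $r=\Phi_1r'$ and $s=\Phi_2s'$ into (1). By (6),
$$\langle E_1r,E_2s\rangle=\langle E_1'r',E_2's'\rangle+\langle\Theta_1H_1'r',E_2\Phi_2s'\rangle+\langle E_1'r',\Theta_2H_2's'\rangle.$$
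The new systems therefore satisfy (1) with
$$A_1'=\Phi_2^{\mathsf T}\bigl(A_1\Psi_1+E_2^{\mathsf T}\Theta_1\bigr),\qquad A_2'=\Phi_1^{\mathsf T}A_2\Psi_2+E_1'^{\mathsf T}\Theta_2.$$
Each old circuit $A_i$ is used once, and all other matrices here have weight $O(LW)$. The cost increases by $O(LW)$. This completes the proof of Lemma 8. ∎

## 7. Proof of Proposition 5

Choose $j\ge1$ such that $L=K^j/2\ge L_0$, and put $K_*=K^j$. Then choose an integer $\rho\ge\max\{\rho_0,2jc_0,2\}$. This order of choices is possible because $L_0$ and $c_0$ do not depend on $\rho$.

We construct, for every power $D$ of $K_*$, a $(D,\alpha)$-hiding product pair with $D$ ports, width at most $q$, and size at most $\rho D$.

For $D=1$, give each system two columns, no checks, and $E=\lambda=(1\;\;1)$. Identity (1) holds with $A_1=A_2=0$. Since $\alpha<1$, no port can be chosen in the definition of hiding. At most one column is chosen, so we can take $z$ to be the unit vector of an unchosen column.

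Given the pair for $D$, put $D'=K_*D=2LD$. Lemma 8 produces a $(D',\alpha/2)$-hiding pair with $D$ ports and size $\rho D'/2$. Apply Lemma 7 to it $j$ times, each time with parameter $D'$. The result is $(D',\alpha)$-hiding, has $K^jD=D'$ ports and width at most $q$, and has size at most
$$\rho D'/2+jc_0D'\le\rho D'.$$
This completes the induction.

After Lemma 8, the row weights are bounded independently of their previous values. Each of the $j$ spreading steps adds $O(K_*)$. So one constant $\Delta$ bounds the row weights in all rounds.

A round ending at $D'$ adds $O(D')$ to the cost. These increments form a geometric series, so the total cost is linear.

By (6), the largest absolute entry of $\lambda_i$ grows by a bounded factor per round. All entries thus have $O(\log D)$ bits, and the construction takes polynomial time. This proves Proposition 5 and completes Theorem 1. ∎

## 8. Proof of Theorem 2

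Put $n=2t+1$. Insert $O(s)$ copy gates into $C$ so that each value is used at most once. Replace every gate by its gadget from Theorem 1. Encode constants using $\mathsf{Sum}_{1,n}$. Each sharing is now on the boundary of at most two gadgets.

Fix the inputs of $C$. By (U) and induction along the circuit, all these sharings are independent uniform sharings of their values. Conditioned on all of them, the executions of the gadgets are independent, each conditioned only on its own boundary.

Fix at most $t$ probes in every gadget. By (S), the probes of each gadget can be sampled from a fixed set of at most $t$ of its boundary shares. In total, at most $2t<n$ shares of any one sharing are needed. These shares are jointly uniform, whatever the inputs of $C$. The distribution of the probed values is therefore independent of the inputs.

For an adaptive adversary, fix its coins. The probability of a transcript consistent with its strategy is the probability that the wires named in that transcript take the values listed in it. This is an event about a fixed admissible set of probes, so its probability is independent of the inputs. This proves part 1.

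For part 2, each gadget has at most $c't$ wires for an absolute integer constant $c'$. Put $p=1/(6c')$. The probability that more than $t$ wires of a given gadget leak is at most
$$\binom{c't}{t}p^t\le(3c'p)^t=2^{-t}.$$
By a union bound, except with probability $O(s2^{-t})$, the set of leaking wires is admissible for part 1. That set is chosen independently of the execution, so part 2 follows. ∎
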